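\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\UU}{\mathcal U}
\newcommand{\HH}{\mathcal H}
\newcommand{\N}{\mathrm N}
\newcommand{\X}{\overline X}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gr}{gr}

\title[Cohomological dimension of class field towers]{The cohomological dimension of the $p$-class field tower of almost every abelian $p$-extension}
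\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime, $k$ a number field and $\Delta$ a nontrivial finite abelian $p$-group. We prove that for $100\%$ of the $\Delta$-extensions $K/k$, ordered by conductor, the spectrum of the full ring of integers of $K$ is a $K(\pi,1)$ for $p$. The Galois group of the $p$-class field tower of such a field is torsion-free. It is a duality group of dimension $2$ if $\mu_p\not\subset k$, and it has cohomological dimension $3$ if $\mu_p\subset k$. In particular, the $2$-class field tower group of almost every quadratic field has cohomological dimension exactly $3$. Finite cohomological dimension was previously known for a finite list of infinite towers, found by computer, with $p=3,5,7$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. The fundamental group of a smooth projective curve of positive genus over a finite field of characteristic $\ne p$ is a duality group at $p$. This is an instance of the extension theorem of Schmidt and Wingberg \cite{SW}, because the group is an extension of $\widehat\Z$ by the geometric fundamental group. This paper concerns the corresponding question for number fields, where there is no such extension.

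For a number field $K$, let $\wt K$ be its maximal unramified pro-$p$ extension, in which real places are required to stay real. Put $G_K=\Gal(\wt K/K)$. This group can be infinite, by Golod and Shafarevich, and all its open subgroups have finite abelianization. Write $h^i(G)=\dim H^i(G,\F)$, let $r(K)$ be the number of archimedean places of $K$, and put $\delta(K)=1$ or $0$ according as $\mu_p\subset K$ or not. Shafarevich proved that
\begin{equation}\label{shaf}
h^2(G_K)-h^1(G_K)\le r(K)-1+\delta(K).
\end{equation}

Let $\X_K$ be $\Spec\OO_K$ with the Artin--Verdier \'etale topology. For $p$-primary coefficients this gives ordinary \'etale cohomology unless $p=2$ and $K$ has a real place. Call $K$ \emph{$p$-aspherical} if $G_K$ is infinite and
\[
H^i(G_K,M)\longrightarrow H^i(\X_K,M)
\]
is bijective for all $i$ and all finite $p$-primary $G_K$-modules $M$. The second condition is the $K(\pi,1)$-property for $p$ studied in \cite{S1}.

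\subsection*{Previous results}
Labute \cite{La} found the first tamely ramified Galois groups $G_S(\Q)(p)$ of cohomological dimension $2$. Schmidt \cite{S1,S2} proved, for odd $p$, that every $\Spec\OO_k$ becomes a $K(\pi,1)$ after removing a suitable finite set $S$ of primes not dividing $p$, and that the resulting groups are duality groups. For $p=2$ see Labute--Min\'a\v c \cite{LM} and Forr\'e \cite{Fo}. All these constructions need $S\neq\varnothing$.

In the unramified case, Maire \cite{Ma} showed that for $p=2$ the group $G_K$ of an imaginary quadratic field almost never has cohomological dimension $2$. Hajir, Maire and Ramakrishna \cite{HMR} pointed out that $\cd G_K$ was unknown for every infinite $G_K$. They expect \eqref{shaf} to be an equality almost always, and proved this for imaginary quadratic fields and $p=2$. Recently Vogel \cite{Vo} gave a criterion in terms of triple Massey products and proved, with computer assistance, that $\cd G_K=2$ for $12\,451$ imaginary quadratic fields of absolute discriminant less than $2^{30}$, with $p\in\{3,5,7\}$. To my knowledge these are the only infinite towers known to have finite cohomological dimension. They give no infinite family of fields of bounded degree, no example with $p=2$ or $p>7$, and no example of dimension $3$.

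\subsection*{New results}
Let $k$ be any number field, $k(p)$ its maximal pro-$p$ extension, and $\delta=\delta(k)$. Then $\delta(K)=\delta$ for all finite extensions $K$ of $k$ in $k(p)$.

\begin{main}\label{A}
Let $\Delta\ne1$ be a finite abelian $p$-group, and order the Galois extensions $K/k$ with group $\Delta$ by the norm of the conductor. For all $K$ outside a set of density zero, $K$ is $p$-aspherical and the following hold, where $F$ runs over the finite extensions of $K$ in $\wt K$.
\begin{enumerate}
\item[(i)] $G_K$ is infinite and torsion-free, and $\cd G_K=2+\delta$.
\item[(ii)] $h^2(G_F)-h^1(G_F)=r(F)-1+\delta$ and $h^3(G_F)=\delta$ for every $F$.
\item[(iii)] $\varprojlim_F\OO_F^\times\otimes\Z_p=0$, the limit being taken with respect to norms.
\item[(iv)] $G_K$ is a duality group if and only if $\delta=0$. Its dualizing module is then $\OO_{\wt K}^\times\otimes\Q_p/\Z_p$.
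\end{enumerate}
\end{main}

For $|\Delta|=p$ this is the ordering by discriminant. Thus the $2$-class tower group has cohomological dimension $3$ for $100\%$ of imaginary quadratic fields and for $100\%$ of real quadratic fields. For odd $p$, the $p$-class tower group is a duality group of dimension $2$ for $100\%$ of cyclic fields of degree $p$.

Behind Theorem~\ref{A} is a criterion that involves only the set of ramified primes. It applies to all $p$-extensions, Galois or not.

\begin{main}\label{B}
Let $T$ be a finite set of primes of $k$. There are a finite set $S$ of primes of $k$, disjoint from $T$, and a set $\EE$ of primes, disjoint from $S\cup T$, such that
\[
\sum_{q\in\EE}\frac{\log \N q}{\N q}<\infty
\]
and the following holds. Let $K\subset k(p)$ be a finite extension of $k$. If every prime of $K$ above $S$ is ramified over $k$, and no prime of $\EE$ ramifies in $K$, then $K$ is $p$-aspherical and satisfies \textup{(i)--(iv)}.
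\end{main}

Here and below, ``prime'' means finite place. Section~\ref{further} gives further consequences, among them infinitely many $p$-aspherical extensions of $k$ with any given nontrivial finite $p$-group as Galois group. The proofs are unconditional and use no machine computation. They do not decide whether every field with an infinite tower is $p$-aspherical.

\subsection*{Method}
Think of a finite set $S$ of primes as a link in a $3$-manifold. Labute and Schmidt study the complement of the link. We study the orbifold with cone angle $2\pi/p$ along it, whose group $\Gamma_S$ has class tower groups as open subgroups. Since $\Gamma_S$ has torsion, the theory of mild groups does not apply to it.

We start from a link of the kind used by Labute and Schmidt and replace each component by two parallel copies. The associated graded algebra becomes an amalgam along tori, so its Hilbert series can be computed (\S\ref{double}). This yields a resolution for $\Gamma_S$ and one aspherical tower (\S\ref{lift}). An argument with norms shows that asphericity survives arbitrary further ramification, including wild and archimedean ramification, outside a set of exceptional primes (\S\ref{acyc}). Combining two such towers makes the exceptional set sparse (\S\ref{goodsets}). Finally, the link is built by successive Chebotarev conditions, so it can be found among the ramified primes of almost every $K$ (\S\ref{count}).

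\section{Acyclic fields}\label{acyc}

For a number field $F$ put
\[
V_\nu(F)=\{a\in F^\times: p^\nu\mid w(a)\text{ for all primes }w\}/F^{\times p^\nu},\qquad V(F)=V_1(F).
\]
There is an exact sequence $0\to\OO_F^\times/p^\nu\to V_\nu(F)\to\Cl_F[p^\nu]\to0$. In particular
\begin{equation}\label{dimV}
\dim V(F)=h^1(G_F)+r(F)-1+\delta(F).
\end{equation}
Write $^*$ for the Pontryagin dual. Artin--Verdier duality (\cite{Bi}; see \cite[\S2]{AC}) gives
\begin{equation}\label{AV}
H^i(\X_F,\Z/p^\nu)^*=\Cl_F/p^\nu,\quad V_\nu(F),\quad\mu_{p^\nu}(F)\qquad\text{for } i=1,2,3,
\end{equation}
and the groups vanish for $i\ge4$. In an unramified extension, pull-back is dual to the norm, and corestriction is dual to the map induced by inclusion. Since $\varinjlim_{F'\subset\wt F}H^1(\X_{F'},\F)=0$, the Hochschild--Serre spectral sequence gives a natural injection
\begin{equation}\label{inj}
H^2(G_F,\F)\hookrightarrow V(F)^*.
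\end{equation}

Call a field $k\subset L\subset k(p)$ \emph{acyclic} if $[L:k]=\infty$ and $\varprojlim V(F)=0$, where $F$ runs over the finite subextensions and the transition maps are norms. The groups $V(F)$ are finite. So the limit vanishes if and only if every $F$ has a finite extension $F_1\subset L$ for which the norm $V(F_1)\to V(F)$ is zero.

\begin{proposition}\label{criterion}
Let $K\subset k(p)$ be a finite extension of $k$. If $\wt K$ is acyclic, then $K$ is $p$-aspherical and satisfies \textup{(i)--(iv)} of Theorem~\ref{A}.
\end{proposition}

\begin{proof}
By \eqref{AV} we have $\varinjlim_{F\subset\wt K}H^j(\X_F,\F)=0$ for all $j\geq1$. For $j=3$ this holds because the norm of a nontrivial $p$-extension kills $\mu_p$. By d\'evissage the same vanishing holds for all finite $p$-primary $G_K$-modules. The Hochschild--Serre spectral sequence shows that $K$ and all its finite extensions in $\wt K$ are $p$-aspherical. Now (i) and (ii) follow from \eqref{dimV} and \eqref{AV}. Assertion (iii) follows from $\varprojlim\OO_F^\times/p\subset\varprojlim V(F)=0$ and Nakayama's lemma.

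Put $D_i(M)=\varinjlim_F H^i(G_F,M)^*$, the limit being taken along the duals of corestriction. By Tate's criterion \cite[(3.4.6)]{NSW}, $G_K$ is a duality group if and only if $D_i(\F)=0$ for $i<\cd G_K$. We have $D_0(\F)=0$ because $G_K$ is infinite. By \eqref{AV} and the principal ideal theorem, $D_1(\F)=0$ and $D_2(\Z/p^\nu)=\OO_{\wt K}^\times/p^\nu$. If $\delta=0$, this proves (iv), since the dualizing module is $\varinjlim_\nu D_2(\Z/p^\nu)$. If $\delta=1$, then $\mu_{p^\infty}(\wt K)$ is finite and nontrivial, so $D_2(\F)\ne0$ although $\cd G_K=3$.
\end{proof}

The next result is an analogue, for branched covers, of Schmidt's theorem on enlarging $S$ \cite[Theorem 4]{S1}.

\begin{proposition}\label{ascent}
Let $k\subset L\subset M\subset k(p)$, with $L$ acyclic and Galois over $k$. Suppose that every prime of $k$ that ramifies in $M$ has infinite residue degree in $L$. Then $M$ is acyclic.
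\end{proposition}

\begin{proof}
Acyclicity passes to increasing unions, and a finite extension of $L$ in $k(p)$ is a tower of cyclic extensions of degree $p$. So let $L\subset M_0\subset M_1\subset M$, where $M_0$ is acyclic and $\Gal(M_1/M_0)=\langle\gamma\rangle$ has order $p$. It suffices to show that $M_1$ is acyclic.

Write $M_1=M_0F_0'$, where $F_0\subset M_0$ is finite over $k$ and $F_0'/F_0$ is cyclic of degree $p$. For $F_0\subset F\subset M_0$ finite over $k$, put $F'=FF_0'$. Let $\Sigma$ be the finite set of primes of $k$ that ramify in $F_0'$. The operator $(\gamma-1)^p$ kills $\varprojlim_F V(F')$, so it suffices to show that every $\gamma$-invariant element $(\alpha_F)$ of this limit is trivial.

Fix $F$. Choose finite extensions $F\subset F_1\subset F_2\subsetneq F_3$ in $M_0$ such that the norm $V(F_1)\to V(F)$ is zero, and every prime of $F_2$ above $\Sigma$ has residue degree over $F_1$ divisible by $p$. The hypothesis on $L$ makes the second condition possible.

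Let $a\in F_3'^\times$ represent $\alpha_{F_3}$. Then $\gamma a/a=c^p$ for some $c\in F_3'^\times$, and $\zeta=N_{F_3'/F_3}c$ lies in $\mu_p(F_3)=\mu_p(k)$. Let $a_2,c_2$ be the norms of $a,c$ to $F_2'$. Then $N_{F_2'/F_2}c_2=\zeta^{[F_3:F_2]}=1$. By Hilbert's Theorem 90, $c_2=\gamma e/e$ for some $e\in F_2'^\times$. Hence $b=a_2/e^p$ lies in $F_2^\times$ and represents $\alpha_{F_2}$.

At primes not above $\Sigma$ the extension $F_2'/F_2$ is unramified, so the valuations of $b$ there are divisible by $p$. At primes above $\Sigma$ the valuations of $N_{F_2/F_1}b$ are divisible by $p$, by the condition on residue degrees. Thus $N_{F_2/F_1}b\in V(F_1)$, and $N_{F_2/F}b$ is a $p$-th power. This element represents $\alpha_F$, so $\alpha_F$ is trivial.
\end{proof}

\section{Choosing primes}\label{primes}

Call a prime $v$ of $k$ \emph{tame} if $\N v\equiv1\pmod p$. The maximal pro-$p$ Galois group of $k_v$ is then generated by a generator $\tau_v$ of inertia and a Frobenius lift $\sigma_v$, with the single relator
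\begin{equation}\label{local}
\sigma_v\tau_v\sigma_v^{-1}\tau_v^{-\N v}.
\end{equation}
Put $\epsilon_v=1$ if $p=2$ and $\N v\equiv3\pmod4$, and $\epsilon_v=0$ otherwise. We fix a place of $k(p)$ above each $v$.

For a finite set $S$ of tame primes, let $G_S$ be the Galois group of the maximal pro-$p$ extension of $k$ unramified outside $S$. Real places are required to stay real. Let $W_S$ be the Frattini quotient of $G_S$. For $v\in S$, let $x_v,y_v\in W_S$ be the images of $\tau_v,\sigma_v$. The quadratic part of \eqref{local} is
\[
\rho_v=y_v\otimes x_v-x_v\otimes y_v-\epsilon_v\,x_v\otimes x_v\in W_S\otimes W_S.
\]
Put $V_S=\ker\bigl(V(k)\to\prod_{v\in S}k_v^\times/k_v^{\times p}\bigr)$. We use three standard facts.

\begin{itemize}
\item[(K1)] $\dim W_S=|S|+1-\delta-r(k)+\dim V_S$.
\item[(K2)] Suppose that $V_S=0$. Let $\mathcal F\to G_S$ be a minimal free presentation, and lift the $\tau_v,\sigma_v$ to $\mathcal F$. Then the elements \eqref{local}, for $v\in S$, are defining relators of $G_S$. If $\delta=1$, any one of them may be omitted.
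\item[(K3)] If $\delta=1$, then $\sum_{v\in S}c_v\rho_v=0$ for some $c_v\in\F^\times$.
\end{itemize}

For (K1) and (K2) see \cite[Chapter 11]{Ko}. Fact (K3) is the reciprocity law. Indeed, for $\chi,\chi'\in W_S^*$ the local invariant of $\chi\cup\chi'$ vanishes outside $S$, and at $v\in S$ it is a fixed nonzero multiple of $(\chi\otimes\chi')(\rho_v)$, by \cite[(3.9.13)]{NSW}.

Call a set $\PP$ of tame primes \emph{rich} if, for every finite Galois extension $E/k$ containing $\mu_p$ and every $g\in\Gal(E/k(\mu_p))$, infinitely many primes of $\PP$ have Frobenius conjugate to $g$. The set of all tame primes is rich, and removing finitely many primes preserves richness.

The following lemma is of Gras--Munnier type. We identify Galois characters with id\`ele class characters.

\begin{lemma}\label{char}
Let $\PP$ be rich, let $\Sigma$ be any finite set of primes, and let $\psi_v:k_v^\times\to\F$ be a character for each $v\in\Sigma$. There are $q\in\PP\setminus\Sigma$ and a global character $\eta$ with values in $\F$ that has local components $\psi_v$ on $\Sigma$, is ramified at $q$, and is unramified at all other places. If $\delta=0$, we may also prescribe the Frobenius of $q$ in any given finite abelian $p$-extension of $k$.
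\end{lemma}

\begin{proof}
Let $\mathbb I$ be the id\`ele group of $k$, and let $\UU^\Sigma$ be the group of id\`eles that are units at the primes outside $\Sigma$. Let $V^\Sigma\subset k^\times/k^{\times p}$ be the finite group of classes whose valuations outside $\Sigma$ are divisible by $p$. The kernel of $\UU^\Sigma/(\UU^\Sigma)^p\to\mathbb I/k^\times\mathbb I^p$ is the image of $V^\Sigma$. Hence a character $\UU^\Sigma\to\F$ extends to a global character if it vanishes on $V^\Sigma$.

Put $E=k(\mu_p,\sqrt[p]{V^\Sigma})$ and identify $\mu_p$ with $\F$. Since $[k(\mu_p):k]$ is prime to $p$, Kummer theory gives $\Gal(E/k(\mu_p))=\Hom(V^\Sigma,\F)$. Choose $q\in\PP\setminus\Sigma$ below a prime with Frobenius $-\sum_v\psi_v|_{V^\Sigma}$. The $p$-th power residue symbol at that prime is a nonzero character $\theta$ of the units of $k_q$, and $\theta+\sum_v\psi_v$ vanishes on $V^\Sigma$. Let $\eta$ be an extension of this character.

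If $\delta=0$, then $\Gal(k(\mu_p)/k)$ acts on $\Gal(E/k(\mu_p))$ through a nontrivial character. So $\Gal(E/k)$ has no quotient of order $p$, and $E$ is linearly disjoint from every abelian $p$-extension of $k$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{add}
Let $\PP$ be rich, $S$ a finite set of tame primes, and $\alpha_v,\beta_v\in\F$ for $v\in S$. There are $q\in\PP\setminus S$, a choice of $\tau_q,\sigma_q$, and a decomposition $W_{S\cup\{q\}}=W_S\oplus\F z$ in which the pair attached to $v\in S$ is
\[
(x_v+\alpha_vz,\ y_v+\beta_vz)
\]
and the pair attached to $q$ is $(z,w)$, with $w\in W_S$. Moreover:
\begin{enumerate}
\item[(a)] if $\delta=0$, then $w$ can be prescribed arbitrarily;
\item[(b)] if $\delta=1$, then $w=\sum_{v\in S}c_v\bigl(\beta_vx_v-\alpha_v(y_v+\epsilon_vx_v)\bigr)$ with all $c_v\ne0$;
\item[(c)] if all $\alpha_v$ vanish, then $\epsilon_q=0$.
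\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{char} with $\psi_v(\tau_v)=\alpha_v$ and $\psi_v(\sigma_v)=\beta_v$. Choose $\tau_q,\sigma_q$ with $\eta(\tau_q)=1$ and $\eta(\sigma_q)=0$, and let $z$ be the image of $\tau_q$. The projection $W_{S\cup\{q\}}\to W_S$ has kernel $\F z$ and identifies $\ker\eta$ with $W_S$. This gives the decomposition. The element $w$ is the Frobenius of $q$ in $W_S$, which gives (a).

If $\delta=1$, apply (K3) to $S\cup\{q\}$, normalized by $c_q=1$. Its component in $z\otimes W_S$ gives (b), and its coefficient of $z\otimes z$ gives (c). If $\delta=0$, then $p$ is odd and (c) is trivial.
\end{proof}

\section{Doubling a link}\label{double}

For a graded vector space $M$, write $M(t)$ for its Hilbert series. For a finite set $S$ of tame primes, define a quotient of the tensor algebra on $W_S$ by
\[
A=\F\langle W_S\rangle/(x_v^p,\ y_vx_v-x_vy_v: v\in S).
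\]
For $v\in S$ let $A_v=\F[x,y]/(x^p)$, mapped to $A$ by $x\mapsto x_v$, $y\mapsto y_v$. Its Hilbert series is $\ell(t)=(1-t^p)/(1-t)^2$.

\begin{proposition}\label{graded}
Every rich set $\PP$ contains a nonempty finite set $S$ with the following properties, where $n=|S|$ and $d=\dim W_S$.
\begin{enumerate}
\item[(a)] $V_{S\setminus\{v\}}=0$ for all $v\in S$.
\item[(b)] Each map $A_v\to A$ is injective, and $A$ is a free right $A_v$-module.
\item[(c)] $A(t)^{-1}=1-dt+n\bigl(2t-1+\ell(t)^{-1}\bigr)-\delta t^2$.
\end{enumerate}
\end{proposition}

We use two facts about connected graded algebras.

\begin{itemize}
\item[(H1)] A connected graded Hopf algebra is free, on either side, over each graded Hopf subalgebra \cite[Theorem 4.4]{MM}.
\item[(H2)] Let $A_1,A_2$ be free on both sides over a common graded subalgebra $B$. Then $A_1$ and $A_2$ embed in the amalgam $A_1*_BA_2$, and
\[
(A_1*_BA_2)(t)^{-1}=A_1(t)^{-1}+A_2(t)^{-1}-B(t)^{-1}.
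\]
\end{itemize}

Fact (H2) follows from the normal form theorem: if $\{1\}\sqcup Z_i$ is a homogeneous $B$-basis of $A_i$, then the alternating words in $Z_1$ and $Z_2$ form a $B$-basis of the amalgam \cite[\S4]{Co}, \cite[\S5.1]{Le}.

The algebras defined by presentations below are Hopf algebras with primitive generators, since their relations are linear combinations of commutators and $p$-th powers of linear forms. A subalgebra generated by linear forms is a Hopf subalgebra. We use no sign rule; to match \cite{MM}, double all degrees.

\begin{proof}[Proof of Proposition~\ref{graded}]
\emph{Step 1: a first link.} This step adapts the construction of \cite{S1,S2}.

A nontrivial element of $V(k)$ is not a $p$-th power in $k(\mu_p)$, so it fails to be a local $p$-th power at infinitely many primes of $\PP$. We can therefore find three disjoint finite subsets $\Sigma\subset\PP$ with $V_\Sigma=0$. Let $S_1=\{v_0,\dots,v_m\}\subset\PP$ contain all three and be so large that $W'=W_{S_1}$ has dimension at least $3$. Then $m\ge2$ by (K1), and $V_{S_1\setminus\{v_i,v_j\}}=0$ for all $i,j$. By (K1) again, $x_{v_i}$ and $x_{v_j}$ are linearly independent for $i\ne j$.

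For $i=1,\dots,m$ in turn, add a prime $q_i\in\PP$ by Lemma~\ref{add}. Take $\beta_{v_0}=\beta_{v_i}=1$, and let all other parameters, including those at $q_1,\dots,q_{i-1}$, be zero. Denote the pair attached to $q_i$ by $(u_i,w_i)$. If $\delta=0$, choose $w_i\in W'$ outside the span of $x_{v_0}$ and $x_{v_i}$. If $\delta=1$, then $w_i$ is a linear combination of $x_{v_0}$ and $x_{v_i}$ with both coefficients nonzero. In either case $\epsilon_{q_i}=0$.

Put $S^0=S_1\cup\{q_1,\dots,q_m\}$, $n_0=|S^0|$ and $d_0=\dim W_{S^0}$. We have $W_{S^0}=W'\oplus W''$, where $W''$ has basis $u_1,\dots,u_m$. The $x_{v_i}$ lie in $W'$, and modulo $W'$ we have $y_{v_0}\equiv u_1+\dots+u_m$ and $y_{v_i}\equiv u_i$ for $i\ge1$. In particular, $x_v$ and $y_v$ are linearly independent for each $v\in S^0$.

No $\rho_v$ has a component in $W''\otimes W''$. The components of $\rho_{v_0}$, $\rho_{v_i}$ and $\rho_{q_i}$ in $W''\otimes W'$ are
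\[
(u_1+\dots+u_m)\otimes x_{v_0},\qquad u_i\otimes x_{v_i},\qquad -u_i\otimes w_i\qquad(1\le i\le m).
\]
If $\delta=0$, these are linearly independent. If $\delta=1$, they are linearly independent after omitting the first, and $\rho_{v_0}$ is a linear combination of the other $\rho_v$ by (K3).

Let $A^0=\F\langle W_{S^0}\rangle/(\rho_v:v\in S^0)$. Choose a basis of $W'$. As in \cite{Fo}, order words first by length, then by the number of letters $u_i$, and then lexicographically, with the $u_i$ larger than the letters of $W'$. The span of the $\rho_v$ has a basis with $n_0-\delta$ distinct leading words, each consisting of some $u_i$ followed by a letter of $W'$. Such words cannot overlap. By Anick's criterion \cite[\S3]{An}, or the diamond lemma,
\begin{equation}\label{A0}
A^0(t)^{-1}=1-d_0t+(n_0-\delta)t^2.
\end{equation}
The presentation gives an exact sequence $(A^0)^{n_0-\delta}\to(A^0)^{d_0}\to A^0\to\F\to0$, and by \eqref{A0} its first map is injective. So $\F$ has projective dimension at most $2$ over $A^0$.

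\smallskip
\emph{Step 2: the boundary tori embed.} For $v\in S^0$, rename the pair $(x_v,y_v)$ in $W_{S^0}$ as $(a_v,b_v)$. The algebra
\[
B_v=\F\langle a,b\rangle/(ba-ab-\epsilon_va^2)
\]
has basis $a^ib^j$ and Hilbert series $(1-t)^{-2}$. We claim that the map $B_v\to A^0$ given by $a\mapsto a_v$, $b\mapsto b_v$ is injective.

Let $B$ be its image. By (H1), $\F$ has projective dimension at most $2$ over $B$. Now $B$ has two independent generators and at least one quadratic relation. Its minimal resolution therefore gives
\[
B(t)\bigl((1-t)^2+P(t)\bigr)=1,
\]
where $P(t)$ counts the remaining relations and has nonnegative coefficients. The series $B(t)$ converges for $0<t<1$, since $B$ is a quotient of $B_v$. If $t^j$ occurred in $P(t)$, we would get $t^j(1+2t)\le t^jB(t)\le1$ for $0<t<1$, which is false near $1$. So $P(t)=0$ and $B=B_v$.

\smallskip
\emph{Step 3: doubling.} For each $v\in S^0$ in turn, add a prime $v'\in\PP$ by Lemma~\ref{add}, with $\alpha_v=-1$ and all other parameters zero. If $\delta=0$, prescribe $w=b_v$. Let $S$ be the resulting set. It contains $S_1$, so (a) holds. We have
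\[
n=2n_0,\qquad d=d_0+n_0,\qquad W_S=W_{S^0}\oplus\bigoplus_{v\in S^0}\F z_v,
\]
and in $W_S$ the pairs attached to $v$ and $v'$ are
\[
(x_v,y_v)=(a_v-z_v,\ b_v),\qquad (x_{v'},y_{v'})=\bigl(z_v,\ \kappa_v(b_v+\epsilon_va_v)\bigr),\qquad\kappa_v\in\F^\times.
\]
Put $s_v=b_v+\epsilon_vx_v$. The four relations of $A$ at $v$ and $v'$ say that $x_v^p=z_v^p=0$ and that $s_v$ commutes with $x_v$ and $z_v$. These are the defining relations of
\[
Q_v=\bigl(\F\langle x,z\rangle/(x^p,z^p)\bigr)\otimes\F[s],\qquad Q_v(t)^{-1}=2\ell(t)^{-1}-(1-t).
\]
Both $A_v$ and $A_{v'}$ embed in $Q_v$, as the subalgebras generated by $x,s$ and by $z,s$.

The assignment $a\mapsto x+z$, $b\mapsto s-\epsilon_vx$ defines a map $B_v\to Q_v$. For $\epsilon_v=0$ this is clear. For $\epsilon_v=1$ we have $p=2$ and $(x+z)^2=xz-zx$, which gives the required relation. The map is injective: no power of $x+z$ vanishes, and as a polynomial in $s$ the image of $a^ib^j$ has leading term $(x+z)^is^j$.

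Comparing presentations, we see that $A$ is obtained from $A^0$ by amalgamating $Q_v$ along $B_v$, successively for all $v\in S^0$. By Step 2 and (H1), fact (H2) applies at each stage. So each $Q_v$ embeds in $A$, and (b) follows by (H1). Finally,
\[
A(t)^{-1}=1-d_0t+(n_0-\delta)t^2+n_0\bigl(2\ell(t)^{-1}-(1-t)-(1-t)^2\bigr),
\]
which simplifies to (c).
\end{proof}

\section{An acyclic tower}\label{lift}

For a finite set $S$ of tame primes, let $L_S$ be the maximal pro-$p$ extension of $k$ that is unramified outside $S$ and has ramification indices dividing $p$. Its group $\Gamma_S$ is the quotient of $G_S$ by the relations $\tau_v^p=1$, and it has Frattini quotient $W_S$. For a finite extension $F$ of $k$ in $L_S$,
\begin{equation}\label{tower}
L_S/F\text{ unramified}\quad\Longrightarrow\quad L_S=\wt F.
\end{equation}
Indeed, replacing $F$ by its Galois closure does not change $\wt F$. Then $\wt F/k$ is a Galois pro-$p$ extension with the same ramification indices as $F/k$, so $\wt F\subset L_S$.

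\begin{proposition}\label{seed}
Let $S$ be as in Proposition~\ref{graded}. Then $L_S$ is acyclic, and every $v\in S$ has infinite residue degree in $L_S$.
\end{proposition}

\begin{proof}
We lift a graded resolution to the group algebra, as Labute \cite{La} does for mild groups. Here the relations have syzygies, and we must check that all of them lift. Write $\Gamma=\Gamma_S$ and $\Lambda=\F[[\Gamma]]$, and fix $v_0\in S$.

\smallskip
\emph{Step 1: the complex.} Let $\mathcal F$ be as in (K2), let $I$ be the augmentation ideal of $\F[[\mathcal F]]$, and let $\mathfrak r$ be the kernel of $\F[[\mathcal F]]\to\Lambda$. Put $X_v=\tau_v-1$ and $Y_v=\sigma_v-1$. By (K2), the closed ideal $\mathfrak r$ is generated by the elements $Y_vX_v-X_vY_v$ and $X_v^p$. We obtain an exact sequence of left $\Lambda$-modules
\[
C_2=\bigoplus_{v\in S}(\Lambda e_v\oplus\Lambda f_v)\xrightarrow{\ \partial\ }C_1=I/\mathfrak rI\cong\Lambda^d\xrightarrow{\ \partial\ }C_0=\Lambda\longrightarrow\F\longrightarrow0,
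\]
where $\partial e_v$ and $\partial f_v$ are the classes of $Y_vX_v-X_vY_v$ and $X_v^p$. The elements
\begin{equation}\label{syz}
X_vf_v,\qquad Y_vf_v-X_v^{p-1}e_v
\end{equation}
are cycles. Indeed, their boundaries are represented by $X_v^pX_v$ and by $(Y_vX_v^{p-1}-X_v^{p-1}Y_v)X_v+X_v^pY_v$, which lie in $\mathfrak rI$.

If $\delta=1$, the commutator relation at $v_0$ is redundant by (K2). So there is also a cycle $c\in C_2$ in which $e_{v_0}$ has coefficient $1$. Let $Z\subset C_2$ be the submodule generated by the elements \eqref{syz} and, if $\delta=1$, by $c$.

Filter $\Lambda$ by the powers of its augmentation ideal. Filter $C_1$ and $C_2$ by giving the basis of $C_1$ degree $1$, each $e_v$ degree $2$, and each $f_v$ degree $p$. Write $C_i^{\ge j}$ for the terms of these filtrations. Then $\partial C_1^{\ge j}=C_0^{\ge j}$ for $j\geq1$.

There is a surjection $\pi:A\to\gr\Lambda$, which is bijective in degrees $\le1$. The presentation of $A$ gives an exact sequence
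\[
P_2=\bigoplus_{v\in S}(Ae_v\oplus Af_v)\to P_1=A\otimes W_S\to P_0=A\to\F\to0,
\]
and $\pi$ induces a surjection of complexes $P_\bullet\to\gr C_\bullet$. If $\pi$ is bijective in degrees $<m$, then $P_i\to\gr C_i$ is bijective in degrees $\le m$ for $i=1,2$. In particular, if $\delta=1$, the degree $2$ part of $c$ is a cycle $\bar c\in P_2$.

\smallskip
\emph{Step 2: the cycles of $P_2$ are generated by the elements $x_vf_v$ and $y_vf_v-x_v^{p-1}e_v$, together with $\bar c$ if $\delta=1$.}

Consider the ideal $\bar J_v=(y,x^{p-1})$ of $A_v$, with generators $e=y$ and $f=x^{p-1}$. All relations between these generators follow from $xf=0$ and $yf=x^{p-1}e$. To see this, reduce a relation modulo $y$ and use that $y$ is not a zero divisor. With $e$ in degree $2$ and $f$ in degree $p$, the Hilbert series of $\bar J_v$ is
\[
t\bigl(\ell(t)-(1+t+\dots+t^{p-2})\bigr)=(2t-1)\ell(t)+1.
\]
The quotient of $P_2$ by the local cycles is $\bar R=\bigoplus_vA\otimes_{A_v}\bar J_v$. By Proposition~\ref{graded}(b) and (c), the kernel of $\bar R\to P_1$ has Hilbert series
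\[
n\bigl(2t-1+\ell(t)^{-1}\bigr)A(t)-dtA(t)+A(t)-1=\delta t^2A(t).
\]
This proves the claim if $\delta=0$.

If $\delta=1$, the map $\bar R\to A\otimes_{A_{v_0}}\bar J_{v_0}\to A$ sends $\bar c$ to $y_{v_0}+\lambda x_{v_0}$ for some $\lambda\in\F$. This element is not a zero divisor in $A_{v_0}$. By freeness, right multiplication by it is injective on $A$. So $A\bar c\subset\bar R$ has Hilbert series $t^2A(t)$ and is the whole kernel.

In both cases we conclude:
\begin{equation}\label{cycles}
\text{the image in $\gr C_2$ of a degree $j$ cycle of $P_2$ lifts to $Z\cap C_2^{\ge j}$.}
\end{equation}

\smallskip
\emph{Step 3: $\pi$ is bijective and $\ker(C_2\to C_1)=Z$.}

Let $m\ge2$, and suppose that $\pi$ is bijective in degrees $<m$. Let $u\in\ker\pi$ have degree $m$. Write $u=\partial\bar\xi$ with $\bar\xi\in P_1$ of degree $m$, and lift $\bar\xi$ to $\xi\in C_1^{\ge m}$. Then $\partial\xi\in C_0^{\ge m+1}$. After changing $\xi$ by an element of $C_1^{\ge m+1}$, we may assume that $\partial\xi=0$. So $\xi=\partial\omega$ for some $\omega\in C_2$.

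Suppose that $\omega\in C_2^{\ge j}$ with $j<m$. Its degree $j$ part is then a cycle of $P_2$. By \eqref{cycles}, we can subtract an element of $Z$ to arrange that $\omega\in C_2^{\ge j+1}$. Repeating this, we reach $\omega\in C_2^{\ge m}$. Then $\bar\xi$ is a boundary in $P_1$, and $u=0$. By induction, $\pi$ is bijective.

Now $P_\bullet=\gr C_\bullet$. By \eqref{cycles}, every cycle of $C_2$ lies in $Z+C_2^{\ge j}$ for all $j$. Since $Z$ is finitely generated, it is closed, so it contains every cycle.

\smallskip
\emph{Step 4: a resolution.} Let $\Lambda_v=\F[[X_v,Y_v]]/(X_v^p)$ be the completed group algebra of $\Z/p\times\Z_p$. The map $\Lambda_v\to\Lambda$ is injective, because the associated graded map is $A_v\to A$. So the decomposition group of $v$ in $\Gamma$ is
\[
D_v=\langle\tau_v\rangle\times\overline{\langle\sigma_v\rangle}\cong\Z/p\times\Z_p.
\]
In particular $\Gamma$ is infinite, and $v$ has infinite residue degree in $L_S$.

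Put $J_v=(Y_v,X_v^{p-1})\subset\Lambda_v$. As in Step 2, the quotient of $C_2$ by the elements \eqref{syz} is $R=\bigoplus_v\Lambda\otimes_{\Lambda_v}J_v$. By Step 3 we have an exact sequence
\begin{equation}\label{res}
0\longrightarrow\Lambda^\delta\longrightarrow R\longrightarrow\Lambda^d\longrightarrow\Lambda\longrightarrow\F\longrightarrow0.
\end{equation}
For $\delta=1$ the first map sends $1$ to $c$. It is injective because the $v_0$-component of $c$ maps to an element of $\Lambda$ with initial form $y_{v_0}+\lambda x_{v_0}$.

\smallskip
\emph{Step 5: comparison with \'etale cohomology.} Let $G$ be an open normal subgroup of $\Gamma$ contained in the Frattini subgroup, and let $F$ be its fixed field. Since $x_v$ and $y_v$ are independent, $G\cap D_v=\overline{\langle\sigma_v^{g}\rangle}$ for some power $g=g_v$ of $p$. So $L_S/F$ is unramified, and $G=G_F$ by \eqref{tower}.

The ideal $J_v$ has finite codimension in $\Lambda_v$. It is therefore free of rank $[D_v:G\cap D_v]$ over the principal ideal domain $\F[[G\cap D_v]]$. By Mackey's formula, $R$ is free of rank $n[\Gamma:G]$ over $\F[[G]]$. So \eqref{res} is a free resolution for $G$. By (K1), and since the archimedean places split in $F$,
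\begin{equation}\label{euler}
1-h^1(G)+h^2(G)-h^3(G)=[\Gamma:G](1-d+n-\delta)=[F:k]\,r(k)=r(F).
\end{equation}

We claim that $h^3(G)\ge\delta$. The norm element of $\F[\Gamma/G]$ is central. It is a left multiple of the norm element $X_v^{p-1}Y_v^{g-1}$ of $D_v/(G\cap D_v)$, and
\[
X_v^{p-1}Y_v^{g-1}J_v\subset Y_v^{g}J_v=(\sigma_v^g-1)J_v.
\]
Hence it annihilates the coinvariants $R_G$. If $\delta=1$, it is therefore a nonzero element of $H_3(G,\F)=\ker(\F[\Gamma/G]\to R_G)$. This proves the claim.

Now \eqref{euler} and \eqref{dimV} give $h^2(G)\ge\dim V(F)$. So \eqref{inj} is bijective. Passing to the limit over $G$, we get $\varinjlim V(F)^*=\varinjlim H^2(G,\F)=0$. Thus $L_S$ is acyclic.
\end{proof}

\section{Exceptional primes and the proof of Theorem \ref{B}}\label{goodsets}

Let $\EE(S)$ be the set of all primes of $k$, tame or not, that have finite residue degree in $L_S$. If $S\subset S'$, then $\EE(S')\subset\EE(S)$. Call a nonempty finite set $S$ of tame primes \emph{good} if
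\[
L_S\text{ is acyclic},\qquad S\cap\EE(S)=\varnothing,\qquad V_{S\setminus\{v\}}=0\ \text{ for all }v\in S.
\]
By Propositions~\ref{graded} and~\ref{seed}, every rich set contains a good set.

\begin{lemma}\label{good}
Let $S$ be good.
\begin{enumerate}
\item[(a)] Every finite set $S'\supset S$ of tame primes that is disjoint from $\EE(S)$ is good.
\item[(b)] Let $K\subset k(p)$ be finite over $k$. If every prime of $K$ above $S$ is ramified over $k$, and no prime of $\EE(S)$ ramifies in $K$, then $\wt K$ contains $L_S$ and is acyclic.
\item[(c)] A prime $q\notin S$ belongs to $\EE(S)$ if and only if its Frobenius in $\Gamma_S$ lies in the inertia group of some prime above $S$.
\item[(d)] If $\PP$ is rich, then so is $\PP\setminus\EE(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Proposition~\ref{ascent} to $L_S\subset L_{S'}$. The other two conditions are immediate.

(b) Tame inertia is procyclic, so $KL_S/K$ is unramified (Abhyankar's lemma). Thus $L_S\subset\wt K$. The primes of $k$ that ramify in $\wt K$ are those that ramify in $K$, so Proposition~\ref{ascent} applies.

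(c) Let $\II\subset\Gamma_S$ be the union of the inertia groups. We must show that it contains every element $g\ne1$ of finite order. The set $\II\setminus\{1\}$ is a finite union of conjugacy classes, so it is compact. It is disjoint from the Frattini subgroup, because (K1) gives $x_v\ne0$ for all $v\in S$.

Suppose that $\langle g\rangle\cap\II=\{1\}$. By compactness, some open subgroup $G$ containing $g$ also satisfies $G\cap\II=\{1\}$. By \eqref{tower} and Proposition~\ref{criterion}, $G$ is torsion-free, which is a contradiction. So some power $g^j$ lies in $\II\setminus\{1\}$. It is not in the Frattini subgroup, so $p\nmid j$. Hence $g\in\langle g^j\rangle\subset\II$.

(d) Each element of $\II$ is centralized by a decomposition group at a prime above $S$, and these groups are infinite and abelian. A conjugacy class with infinite centralizer has Haar measure zero. So $\II$ is a closed null set.

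Let $(E,g)$ be as in the definition of richness. The elements of $\Gal(EL_S/k)$ that restrict to $g$ and do not map into $\II$ form a nonempty open set. This set contains a coset of an open normal subgroup. So it contains a Frobenius element of infinitely many primes of $\PP$, and these primes lie outside $\EE(S)$ by (c).
\end{proof}

Call a good set $S$ \emph{very good} if $\sum_{q\in\EE(S)}(\log\N q)/\N q<\infty$.

\begin{proposition}\label{sparse}
Let $\PP$ be rich.
\begin{enumerate}
\item[(a)] $\PP$ contains a very good set.
\item[(b)] Let $S\subset\PP$ be good, and let $T$ be any finite set of primes of $k$. There is a good set $S'$ with $S\subset S'\subset\PP$ and $\EE(S')\subset\EE(S)\setminus T$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Choose a good set $S_1\subset\PP$. By Lemma~\ref{good}(d), we can then choose a good set $S_2\subset\PP\setminus(S_1\cup\EE(S_1))$. The union $S=S_1\cup S_2$ is good by Lemma~\ref{good}(a).

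Every inertia group in $\Gamma_S$ has trivial image in $\Gamma_{S_1}$ or in $\Gamma_{S_2}$. By Lemma~\ref{good}(c), every prime of $\EE(S)$ therefore splits completely in $L_{S_1}$ or in $L_{S_2}$. Each $L_{S_i}$ is an infinite unramified Galois extension of the number field fixed by the Frattini subgroup. By an unconditional theorem of Ihara \cite{Ih}, the sum of $(\log\N w)/\N w$ over the primes $w$ that split completely in such an extension converges. So $S$ is very good.

(b) We may assume that $T\subset\EE(S)$. By Lemmas~\ref{char} and~\ref{good}(d), there are distinct primes $q_1,q_2\in\PP\setminus(S\cup\EE(S))$ and characters $\eta_1,\eta_2$ of order $p$ such that $\eta_i$ is ramified exactly at $q_i$ and is locally nontrivial at every prime of $T$. The set $S'=S\cup\{q_1,q_2\}$ is good. Each inertia group in $\Gamma_{S'}$ is killed by $\eta_1$ or by $\eta_2$, whereas the Frobenius of a prime of $T$ is killed by neither. By Lemma~\ref{good}(c), $T\cap\EE(S')=\varnothing$.
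\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Apply both parts of Proposition~\ref{sparse} to the set of tame primes outside $T$. This gives a very good set $S$, disjoint from $T$, with $T\cap\EE(S)=\varnothing$. Put $\EE=\EE(S)$, and apply Lemma~\ref{good}(b) and Proposition~\ref{criterion}.
\end{proof}

\section{Counting fields and the proof of Theorem \ref{A}}\label{count}

By Lemma~\ref{good}(b) and Proposition~\ref{criterion}, Theorem~\ref{A} follows from the next statement.

\begin{proposition}\label{density}
Let $\Delta\ne1$ be a finite abelian $p$-group and $T$ a finite set of primes of $k$. For all $\Delta$-extensions $K/k$ outside a set of density zero, the set $\mathcal R$ of ramified primes has the following property:
\begin{equation}\label{prop}
\text{there is a good set $S\subset\mathcal R$ with $(\mathcal R\cup T)\cap\EE(S)=\varnothing$.}
\end{equation}
\end{proposition}

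\begin{proof}
The counting method is standard. Wood \cite{Wo} obtains much more precise results than we need.

\smallskip
\emph{Step 1: local characters.} Let $\UU=\prod_vU_v$ be the product of the local unit groups over all primes, and let $\HH=\Hom_{\rm cts}(\UU,\Delta)$. Each $\psi\in\HH$ has a conductor $\mathfrak f(\psi)$ and a set of ramified primes. Let $H(x)$ be the number of $\psi$ with $\N\mathfrak f(\psi)\le x$.

The series $\sum_\psi\N\mathfrak f(\psi)^{-s}$ is an Euler product. Its factor at $v\nmid p$ is $1+m_v\N v^{-s}$, where $m_v$ is the number of nontrivial elements of $\Delta$ of order dividing $\N v-1$. So the series equals
\[
g(s)\prod_C\zeta_{k(\mu_{|C|})}(s)^{b_C},\qquad b_C=\frac{|(\Z/|C|)^\times|}{[k(\mu_{|C|}):k]}\in\Z_{>0}.
\]
Here $C$ runs over the nontrivial cyclic subgroups of $\Delta$, the function $g$ is holomorphic for $\Re s>1/2$, and $g(1)\ne0$. Put $b(\Delta)=\sum_Cb_C$. The Ikehara--Delange theorem \cite{De} gives
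\[
H(x)\sim c\,x(\log x)^{b(\Delta)-1},\qquad c>0.
\]

The same argument applies after changing finitely many Euler factors. So, for the density on $\HH$, any finitely many of the events ``$v$ is ramified'', with $v$ tame, are independent, and they have probabilities
\[
\pi_v=\frac{m_v}{\N v+m_v}\ge\frac1{\N v+1}.
\]
Removing the component at $v$ also gives a uniform bound. For all $v\nmid p$ and all $x\geq1$,
\begin{equation}\label{tail}
\#\{\psi\text{ ramified at }v:\N\mathfrak f(\psi)\le x\}\le|\Delta|\,H(x/\N v)\le c_1H(x)/\N v,
\end{equation}
where $c_1$ depends only on $k$ and $\Delta$.

\smallskip
\emph{Step 2: property \eqref{prop} has density one in $\HH$.} Form a random set $\PP$ by including each tame prime $v$ independently with probability $\pi_v$. Richness involves countably many Chebotarev sets, and $\sum\pi_v$ diverges on each of them. By the Borel--Cantelli lemma, $\PP$ is almost surely rich.

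Fix $\varepsilon>0$. There are only countably many finite sets of primes. By Proposition~\ref{sparse}(a), there is therefore a finite family $\mathcal S$ of very good sets such that $\PP$ contains a member of $\mathcal S$ with probability greater than $1-\varepsilon$. Choose a finite set $T'$, containing $T$ and the primes above $p$, so large that
\[
\EE'=\bigcup_{S\in\mathcal S}\EE(S)\setminus T'\qquad\text{satisfies}\qquad\sum_{q\in\EE'}\frac1{\N q}<\varepsilon.
\]
By Proposition~\ref{sparse}(b), a rich set that contains a member of $\mathcal S$ also contains a good set $S'$ with $\EE(S')\subset\EE'$. So there is a finite family $\mathcal S'$ of such sets $S'$ such that $\PP$ contains one of them with probability greater than $1-2\varepsilon$.

This last event depends on finitely many primes. Hence the $\psi\in\HH$ that are ramified at all primes of some $S'\in\mathcal S'$ have density greater than $1-2\varepsilon$. By \eqref{tail}, the $\psi$ that are ramified at some prime of $\EE'$ have upper density at most $c_1\varepsilon$. So \eqref{prop} holds with lower density at least $1-(2+c_1)\varepsilon$. Now let $\varepsilon\to0$.

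\smallskip
\emph{Step 3: passage to fields.} Let $p^\nu$ be the exponent of $\Delta$. The map $\UU/\UU^{p^\nu}\to\mathbb I/k^\times\mathbb I^{p^\nu}$ has finite kernel and cokernel, because $V_\nu(k)$ and the narrow class group are finite. So the restriction map
\[
\Hom_{\rm cts}(\mathbb I/k^\times,\Delta)\longrightarrow\HH
\]
has finite kernel and cokernel. It preserves the finite part of the conductor. By Step 2, only $o(H(x))$ fields with conductor of norm at most $x$ violate \eqref{prop}.

It remains to show that the total number of fields is $\gg H(x)$. Choose representatives $\psi_1,\dots,\psi_j$ of the cokernel, with conductors of norm at most $c_2$. If $\N\mathfrak f(\psi)\le x/c_2$, then some $\psi-\psi_i$ extends to a global homomorphism with conductor of norm at most $x$. So there are at least $H(x/c_2)/j\gg H(x)$ such homomorphisms. Only $o(H(x))$ of them fail to be surjective, since $b(\Delta')<b(\Delta)$ for every proper subgroup $\Delta'$. Each field corresponds to $|\mathrm{Aut}\,\Delta|$ surjections. This completes the proof.
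\end{proof}

\section{Further consequences}\label{further}

\begin{corollary}
For every number field $k$ and every finite $p$-group $P\ne1$, there are infinitely many Galois extensions $K/k$ with group $P$ that are $p$-aspherical and satisfy \textup{(i)--(iv)}.
\end{corollary}

\begin{proof}
By Shafarevich's theorem \cite[(9.6.1)]{NSW}, there is a surjection $\varphi:\Gal(k(p)/k)\to P$. Let $T$ be its set of ramified primes, and let $S$ and $\EE=\EE(S)$ be as in the proof of Theorem~\ref{B}. Let $C\subset P$ be central of order $p$. By Lemmas~\ref{char} and~\ref{good}(d), for infinitely many $q\notin S\cup T\cup\EE$ there is a character $\eta$ with values in $C$ that is ramified exactly at $S\cup\{q\}$. The image of $\varphi\eta$ contains $C$, as the inertia group at $q$, and it surjects onto $P/C$. So $\varphi\eta$ cuts out a $P$-extension that is ramified at $q$ and to which Theorem~\ref{B} applies.
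\end{proof}

In Schmidt's theorem the field is fixed and the set of removed primes must be enlarged. We can instead fix any set of primes and vary the field.

\begin{corollary}
Let $T$ be any nonempty finite set of primes of $k$, and let $\Delta$ be as in Theorem~\ref{A}. For $100\%$ of the $\Delta$-extensions $K/k$, the complement $Y_K\subset\X_K$ of the primes above $T$ is a $K(\pi,1)$ for $p$. The maximal pro-$p$ extension of such a $K$ unramified outside $T$ has a Galois group of cohomological dimension at most $2$.
\end{corollary}

\begin{proof}
Let $K$ satisfy \eqref{prop}. Then $\wt K$ is acyclic, and the primes above $T$ have infinite residue degree in $\wt K$. For $K\subset F\subset\wt K$ finite, the localization sequence with coefficients $\F$ reads
\[
H^2(\X_F)\to H^2(Y_F)\to\bigoplus_{w\mid T}H^2(F_w)\to H^3(\X_F)\to H^3(Y_F)\to0;
\]
compare \cite[\S3]{S1}. The third map is dual to $\mu_p(F)\to\bigoplus_w\mu_p(F_w)$, so it is surjective. Hence $H^i(Y_F)=0$ for $i\ge3$. The first and third terms vanish in the limit over $F$, so $H^2(Y_{\wt K})=0$. By d\'evissage, the cohomology in degrees $\ge2$ vanishes on every finite \'etale $p$-cover of $Y_{\wt K}$, and hence on the universal pro-$p$ cover of $Y_K$. The Hochschild--Serre spectral sequence gives both assertions.
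\end{proof}

Finally, the extension theorem of \cite{SW} now applies to these groups. It shows that, unlike the fundamental groups of curves over finite fields, they do not arise as extensions of lower-dimensional duality groups with finitely presented kernel.

\begin{corollary}
Let $\delta=0$, and let $K$ satisfy the conclusions of Theorem~\ref{A}. Then every nontrivial finitely presented closed normal subgroup $H$ of $G_K$ is open.
\end{corollary}

\begin{proof}
Since $\cd H\le2$, all cohomology groups of $H$ with finite $p$-primary coefficients are finite. Since $G_K$ is a duality group, \cite[Theorem 1]{SW} shows that $G_K/H$ has virtual cohomological dimension $2-\cd H\le1$. So $G_K/H$ has an open free pro-$p$ subgroup. This subgroup has finite abelianization, and is therefore trivial.
\end{proof}

\begin{thebibliography}{HMR}

\bibitem[AC]{AC} E. Ahlqvist and M. Carlson, \emph{The \'etale cohomology ring of the ring of integers of a number field}, arXiv:1803.08437.

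\bibitem[An]{An} D. Anick, \emph{Non-commutative graded algebras and their Hilbert series}, J. Algebra 78 (1982), 120--140.

\bibitem[Bi]{Bi} M. Bienenfeld, \emph{An \'etale cohomology duality theorem for number fields with a real embedding}, Trans. Amer. Math. Soc. 303 (1987), 71--96.

\bibitem[Co]{Co} P. M. Cohn, \emph{On the free product of associative rings}, Math. Z. 71 (1959), 380--398.

\bibitem[De]{De} H. Delange, \emph{G\'en\'eralisation du th\'eor\`eme de Ikehara}, Ann. Sci. \'Ecole Norm. Sup. 71 (1954), 213--242.

\bibitem[Fo]{Fo} P. Forr\'e, \emph{Strongly free sequences and pro-$p$-groups of cohomological dimension $2$}, J. reine angew. Math. 658 (2011), 173--192.

\bibitem[HMR]{HMR} F. Hajir, C. Maire and R. Ramakrishna, \emph{Deficiency of $p$-class tower groups and Minkowski units}, arXiv:2103.09508.

\bibitem[Ih]{Ih} Y. Ihara, \emph{How many primes decompose completely in an infinite unramified Galois extension of a global field?}, J. Math. Soc. Japan 35 (1983), 693--709.

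\bibitem[Ko]{Ko} H. Koch, \emph{Galois Theory of $p$-Extensions}, Springer, 2002.

\bibitem[La]{La} J. Labute, \emph{Mild pro-$p$-groups and Galois groups of $p$-extensions of $\Q$}, J. reine angew. Math. 596 (2006), 155--182.

\bibitem[LM]{LM} J. Labute and J. Min\'a\v c, \emph{Mild pro-$2$-groups and $2$-extensions of $\Q$ with restricted ramification}, J. Algebra 332 (2011), 136--158.

\bibitem[Le]{Le} J.-M. Lemaire, \emph{Alg\`ebres connexes et homologie des espaces de lacets}, Lecture Notes in Math. 422, Springer, 1974.

\bibitem[Ma]{Ma} C. Maire, \emph{On the quotients of the maximal unramified $2$-extension of a number field}, Doc. Math. 23 (2018), 1263--1290.

\bibitem[MM]{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

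\bibitem[S1]{S1} A. Schmidt, \emph{Rings of integers of type $K(\pi,1)$}, Doc. Math. 12 (2007), 441--471.

\bibitem[S2]{S2} A. Schmidt, \emph{\"Uber Pro-$p$-Fundamentalgruppen markierter arithmetischer Kurven}, J. reine angew. Math. 640 (2010), 203--235; English version arXiv:0806.1863.

\bibitem[SW]{SW} A. Schmidt and K. Wingberg, \emph{Extensions of profinite duality groups}, arXiv preprint, September 2008.

\bibitem[Vo]{Vo} D. Vogel, \emph{Mild $p$-class tower groups of imaginary quadratic fields}, arXiv:2608.17072.

\bibitem[Wo]{Wo} M. M. Wood, \emph{On the probabilities of local behaviors in abelian field extensions}, Compos. Math. 146 (2010), 102--128.

\end{thebibliography}

\end{document}
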